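\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\avg}[1]{\langle #1 \rangle}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Spin glasses and the Sompolinsky-Zippelius exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that equilibrium Glauber dynamics for the Sherrington-Kirkpatrick model relaxes by an exact power law at every point of the spin glass phase. In the infinite volume limit, the spin autocorrelation satisfies $C(t)-q_*\sim c\,t^{-a}$, where $q_*$ is the top of the support of the Parisi measure $\mu$ and $\Gamma(1-a)^2/\Gamma(1-2a)=\mu([0,q_*))$. We also find the scaling limit of the autocorrelation, and the rate of divergence of the relaxation time, as the de Almeida-Thouless line is approached. As an application, time averages of the spins satisfy the Thouless-Anderson-Palmer equations throughout the spin glass phase, with an error bound. The power law extends to marginally stable mixed $p$-spin models.
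\end{abstract}

\maketitle

\section{Introduction and results}
\subsection{The Sherrington-Kirkpatrick model and its dynamics}
Fix $\beta>0$ and $h\in\rr$, and let $g_{ij}=g_{ji}$, $i<j\le N$, be independent standard Gaussian variables. The Sherrington-Kirkpatrick (SK) model is the probability measure $G$ on $\{-1,1\}^N$ proportional to $e^{H}$, where
\[
H(\sigma)=\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i .
\]
We write $\avg{\cdot}$ for averages under $G$ and $R(\sigma,\sigma')=\sigma\cdot\sigma'/N$ for the overlap. The local field $y_i(\sigma)$ is the coefficient of $\sigma_i$ in $H$. In the Glauber dynamics each site has a Poisson clock of rate one, and when it rings, $\sigma_i$ is replaced by a random sign with mean $\tanh y_i$. We always draw $\sigma(0)$ from $G$. Our subject is the autocorrelation function
\[
C_N(t)=\ee R(\sigma(0),\sigma(t)),\qquad C(t)=\lim_{N\to\infty}C_N(t).
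\]
We will see that the limit exists and that $R(\sigma(0),\sigma(t))\to C(t)$ in probability.

The number $C(\infty)$ is the order parameter of Edwards and Anderson \cite{ea}. Sompolinsky and Zippelius \cite{sz} predicted that the whole spin glass phase is dynamically critical: $C(t)$ should approach its limit like $t^{-a}$, with an exponent that varies continuously with the temperature and the field. They worked with soft spins; Ising spins were considered by Sommers \cite{sommers}. A recipe for reading the exponent from the statics was proposed in \cite{cflprr, pr}. Recently Szamel \cite{szamel} derived closed equations for the Glauber dynamics at and above the critical temperature. None of these arguments is rigorous.

On the mathematical side, infinite volume limits of SK dynamics go back to Ben Arous and Guionnet \cite{bg} and Grunwald \cite{grunwald}. Dembo and Subag \cite{ds} treated spherical models started from a Gibbs measure with at most one step of replica symmetry breaking. For the SK model at $h=0$, the preprints \cite{oa1,oa2} give a spectral gap when $\beta<1$ and the mixing time exponent when $\beta=1$. We do not know of an earlier proof of the power law at any point of the spin glass phase.

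\subsection{The Parisi measure}
It costs little to be more general. In a mixed $p$-spin model, $H-h\sum\sigma_i$ is a centered Gaussian process with covariance $N\xi(R(\sigma,\sigma'))$, where $\xi(r)=\sum_{p\ge2}\beta_p^2r^p$ and $0<\xi(2)<\infty$. Up to an additive constant in $H$, the SK model has $\xi(r)=\beta^2r^2/2$.

For a probability measure $\mu$ on $[0,1]$, let $\Phi$ solve
\[
\Phi_q+\tfrac12\xi''(q)\bigl(\Phi_{xx}+\mu([0,q])\Phi_x^2\bigr)=0,\qquad \Phi(1,x)=\log\cosh x .
\]
The limiting free energy is the minimum over $\mu$ of $\log2+\Phi(0,h)-\frac12\int_0^1 q\xi''(q)\mu([0,q])\,dq$ \cite{talagrand, panchenko}. The minimizer is unique \cite{ac1}. From now on $\mu$ denotes this minimizer, the Parisi measure, and $q_*$ is the largest point of its support. With $B$ a Brownian motion, put
\[
dX_q=\xi''(q)\mu([0,q])\Phi_x(q,X_q)\,dq+\sqrt{\xi''(q)}\,dB_q,\qquad X_0=h,
\]
and $S(q)=\ee\Phi_x(q,X_q)^2$. It is known \cite{ac2, chen, jt} that $S$ is $C^1$, that $S'=\xi''\,\ee\Phi_{xx}^2$, and that
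\begin{equation}\label{opt}
S(q)=q\ \text{ on the support of }\mu,\qquad S'(q_*)\le1 .
\end{equation}
For $q\ge q_*$ we have $\Phi_x(q,x)=\tanh x$. It follows that for $q_*\le q\le q'$,
\begin{equation}\label{mixture}
X_{q'}\stackrel{d}{=}X_q+ks+\sqrt k\,w,\qquad k=\xi'(q')-\xi'(q),
\end{equation}
where $s$ is a sign with conditional mean $\tanh X_q$ and $w$ is an independent standard Gaussian. The conditional mean of $s$, given $X_q$ and the right side of \eqref{mixture}, is the hyperbolic tangent of the latter.

The `spin glass phase' of the SK model is the set of $(\beta,h)$ where $\mu$ is not a point mass. At $h=0$ this means $\beta>1$. For $h\ne0$ it is bounded by the de Almeida-Thouless (AT) line, on which $\mu$ is a point mass and $S'(q_*)=1$ \cite{toninelli, l1}. We use the following theorem of Lopatto (Theorem 1.1 in each of \cite{l2,l3}): in the spin glass phase, the support of $\mu$ is a nondegenerate interval.

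\subsection{The power law}
For the SK model, let
\begin{equation}\label{theta}
m=\tanh X_{q_*},\qquad v=1-m^2,\qquad \theta=\frac{2\,\ee(m^2v^2)}{\ee(v^3)} .
\end{equation}
If $0<\theta<1$, there is a unique $a\in(0,1/2)$ such that
\begin{equation}\label{adef}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\theta .
\end{equation}
The following is our main result.

\begin{thm}\label{main}
Suppose that $(\beta,h)$ lies in the spin glass phase of the SK model, or on the AT line with $h\neq0$. Then $0<\theta<1$, and there is a constant $c=c(\beta,h)\in(0,\infty)$ such that
\[
C(t)-q_*\sim c\,t^{-a}\qquad\text{as } t\to\infty .
\]
In the spin glass phase, $\theta=\mu([0,q_*))$.
\end{thm}

Thus the mass of the top atom of the Parisi measure determines the dynamical exponent. The bound $\mu([0,q_*))<5/8$ from \cite{l2,l3} gives $1/3<a<1/2$ in the whole phase. The limit $N\to\infty$ is taken first, so the theorem says nothing about times that grow with $N$.

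The exponent does not depend on the update rule. The next statement covers the Metropolis rule, for example.

\begin{cor}
In the setting of Theorem \ref{main}, take any single-flip dynamics that is reversible for $G$ and whose rates lie between $b$ and $1/b$ times the Glauber rates, with $b>0$ fixed. Then every limit point $\tilde C$ of its autocorrelation functions satisfies $\tilde C(t)-q_*\asymp t^{-a}$ for $t\ge1$.
\end{cor}
\begin{proof}
Here and throughout the paper, put
\[
\wh f(\lambda)=\lambda\int_0^\infty e^{-\lambda t}f(t)\,dt .
\]
If $L$ is the generator, then $\wh C_N(\lambda)=N^{-1}\sum_i\ee\avg{\sigma_i\,\lambda(\lambda-L)^{-1}\sigma_i}$. Comparing Dirichlet forms, we see that the transform of $\tilde C$ lies between $\wh C(b\lambda)$ and $\wh C(\lambda/b)$. So the decreasing function $f=\tilde C-q_*$ has $\wh f(\lambda)\asymp\lambda^a$ for $\lambda\le 1$. Now use $f(t)\le2\wh f(1/t)$ and $f(t)\ge \wh f(\epsilon/t)-(\epsilon/t)\int_0^tf$, with $\epsilon$ small.
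\end{proof}

\subsection{Approaching the AT line}
On the replica symmetric side, we measure the distance to the AT line by
\[
\delta=\frac{1-\beta^2\ee(v^2)}{\beta^4\,\ee(v^3)} .
\]
The next theorem shows that the power law is cut off at times of order $\delta^{-1/a}$, and identifies the crossover.

\begin{thm}\label{scaling}
Let $(\beta,h)$ lie on the AT line, with $h\ne0$, and let $\theta,a,c$ be as in Theorem \ref{main}. Let $(\beta_n,h_n)\to(\beta,h)$ be points where the Parisi measure is a point mass at $q_n$ and $\delta_n>0$. Define $C_n,\theta_n,a_n$ at these points as above, with $N=\infty$. Then for each $t>0$,
\[
\frac{C_n(\delta_n^{-1/a_n}t)-q_n}{\delta_n}\to f(t),
\]
where $f$ is the unique completely monotone function such that
\begin{equation}\label{scaleq}
f(t)+\frac{d}{dt}\int_0^tf(t-u)f(u)\,du=\theta f(t)^2,\qquad f(t)\sim ct^{-a}\ \text{ as }t\to0 .
\end{equation}
Moreover $f$ is integrable, and
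\[
\int_0^\infty(C_n(t)-q_n)\,dt\sim\delta_n^{1-1/a_n}\int_0^\infty f(t)\,dt .
\]
\end{thm}
\noindent Recall that a completely monotone function is the Laplace transform of a positive measure on $[0,\infty)$. By reversibility, $C_N$ is such a function.

\subsection{The TAP equations for time averages}
Chatterjee \cite{chatterjee} proved that at high temperature the quenched law of a local field is close to a mixture of two Gaussians, and deduced the Thouless-Anderson-Palmer (TAP) equations. At low temperature, Auffinger and Jagannath \cite{aj2} obtained TAP equations inside the pure states of generic models. We show that both conclusions of \cite{chatterjee} hold in the spin glass phase if Gibbs averages are replaced by averages along one trajectory.

Let a bar denote the average over the time interval $[0,T]$. Put $\kappa=\beta^2(1-q_*)$ and
\[
r_i=\frac\beta{\sqrt N}\sum_{j\ne i}g_{ij}\overline{\sigma_j}+h-\kappa\,\overline{\sigma_i},\qquad
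\nu_r=\sum_{s=\pm1}\frac{1+s\tanh r}{2}\,\mathcal N(r+\kappa s,\kappa).
\]

\begin{thm}\label{tap}
In the setting of Theorem \ref{main}, there is a constant $c'=c'(\beta,h)$ such that for all $T\ge1$ and all bounded continuous $u$,
\begin{align*}
\limsup_{N\to\infty}\ \ee\Bigl(\overline{u(y_i)}-\int u\,d\nu_{r_i}\Bigr)^2&\le c'\|u\|_\infty^2T^{-2a},\\
\limsup_{N\to\infty}\ \ee\bigl(\overline{\sigma_i}-\tanh r_i\bigr)^2&\le c'\,T^{-2a}.
\end{align*}
\end{thm}
\noindent By Theorem \ref{main}, averages of $\sigma_i$ over consecutive windows of length $T$ differ by order $T^{-a/2}$. The TAP equations hold to the square of this accuracy.

\subsection{Mixed $p$-spin models}
For general $\xi$, let $q$ be the largest solution of $S(q)=q$ in $[q_*,1]$. Put $m=\tanh X_q$ and $v=1-m^2$, and when $q>0$ let
\begin{equation}\label{theta2}
\theta=\frac{1}{\ee(v^3)}\Bigl(2\,\ee(m^2v^2)+\frac{\xi'''(q)\,\ee(v^2)}{2\xi''(q)^2}\Bigr),\qquad
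\delta=\frac{1-S'(q)}{\xi''(q)^2\,\ee(v^3)} .
\end{equation}
By It\^o's formula, the right derivative $S''(q)$ equals $-2\xi''(q)^2\ee(v^3)(1-\theta)$.

\begin{thm}\label{general}
Suppose that $q>0$, $S'(q)=1$ and $S''(q)<0$. Then $0<\theta<1$, and $C(t)-q\sim ct^{-a}$ for some $c\in(0,\infty)$, with $a$ given by \eqref{adef}.
\end{thm}
\noindent When $h=0$ and $\mu$ is the point mass at $0$, the hypotheses describe a nondegenerate dynamical transition in the sense of Kirkpatrick and Thirumalai \cite{kt}. Exponents for that case were computed by replica methods in \cite{flpr}.

\subsection{One spin in a Gaussian bath}
Fix $x\in\rr$ and a bounded completely monotone function $K$. Let $\eta$ be a centered stationary Gaussian process with covariance $K$, and let $s_0$ be an independent sign with mean $\tanh x$. A spin $s(t)$ starts from $s_0$. At the points $t_1<t_2<\cdots$ of a rate one Poisson process, it takes a new value $s_k$ with mean $\tanh y(t_k)$, where
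\begin{equation}\label{eff}
\begin{split}
y(t)&=x+\eta(t)+K(t)s_0-\int_0^tK'(t-u)s(u)\,du\\
&=x+\eta(t)+K(0)s(t)-\sum_{t_j\le t}K(t-t_j)(s_j-s_{j-1}).
\end{split}
\end{equation}
We call $(s,y)$ the $(x,K)$-process, and put $\chi_{x,K}(t)=\ee(s_0s(t))$. Given the update times, $\eta$ and $s_0$, the values $s_1,\dots,s_n$ have probability $\prod_k\frac12(1+s_k\tanh y(t_k))$. Hence the finite dimensional laws are continuous in $x$ and under pointwise convergence of $K$. At $x=0$ this is the kind of self-consistent description found in \cite{szamel}. We need it at all temperatures.

\begin{prop}\label{dmft}
For every $\xi$ and $h$, $R(\sigma(0),\sigma(t))\to C(t)$ in probability, where $C$ is the unique completely monotone function with $C(0)=1$, $C\ge q_*$ and
\begin{equation}\label{fixed}
C=\ee\chi_{x,K},\qquad x=X_{q_*},\quad K=\xi'(C)-\xi'(q_*).
\end{equation}
The finite dimensional laws of $(\sigma_i(t),y_i(\sigma(t)))$ converge to those of this $(x,K)$-process.
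\end{prop}
\noindent By \eqref{mixture} and \eqref{eff}, the process is unchanged if $q_*$ is replaced in \eqref{fixed} by any number in $[q_*,C(\infty)]$.

Equation \eqref{fixed} involves the entire history of the spin, and it is not of the explicit form studied in mode-coupling theory \cite{gotze}. The following lemma is what makes its long time behavior accessible. Let $\Psi_x(k)=\ee\tanh^2(x+ks_0+\sqrt k\,w)$, with $w$ standard Gaussian.

\begin{lmm}\label{key}
Let $m=\tanh x$, $v=1-m^2$ and $k_n=\wh{K^n}(\lambda)$. Then for all $\lambda>0$,
\begin{align}
\wh\chi_{x,K}(\lambda)&\ge\Psi_x(k_1)+\frac{\lambda}{1+\lambda}\bigl(1-\Psi_x(k_1)\bigr)^2,\label{key1}\\
1-\wh\chi_{x,K}(\lambda)&=\frac{v}{1+vk_1+2m^2vk_2}+O(k_3+\lambda).\label{key2}
\end{align}
The implied constant depends only on an upper bound for $K(0)$.
\end{lmm}
\noindent No decay of $K$ is assumed. The proof is in Subsection \ref{keysec}.

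\subsection{The comparison lemma}
Lemma \ref{key} leads to an approximate quadratic equation for $C-q$. In the physics literature one finds \eqref{adef} by inserting a power into this equation. To show that the solution must be asymptotic to a power, we use the following observation.

\begin{lmm}\label{comp}
Let $f(t)=\int e^{-\omega t}\varrho(d\omega)$ be completely monotone and let $f_1,f_2\ge0$. Then
\begin{equation}\label{prod}
\wh{ff_1}(\lambda)=\int\frac{\lambda}{\lambda+\omega}\,\wh f_1(\lambda+\omega)\,\varrho(d\omega).
\end{equation}
In particular, if $\wh f_1\le\wh f_2$ on $[\lambda,\infty)$, then $\wh{ff_1}(\lambda)\le\wh{ff_2}(\lambda)$.
\end{lmm}
\begin{proof}
Interchange the integrals over $t$ and $\omega$.
\end{proof}

Section 2 describes the main steps, and Section 3 contains the proofs.

\section{Proof outlines}
\noindent{\it Sketch of the proof of Proposition \ref{dmft}.}
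Overlaps along a trajectory concentrate, by a gradient bound for the semigroup and the log-concavity of the disorder given $\sigma(0)$. If one spin is removed, the field at its site therefore becomes a Gaussian process. Putting the spin back is a Girsanov transformation. In the limit it is a Cameron-Martin shift, which produces the memory term in \eqref{eff}.

\vskip.1in
\noindent{\it Sketch of the proof of Lemma \ref{key}.}
When $K$ is a finite sum of exponentials, the spin is one coordinate of a reversible Markov process whose invariant law is a mixture of two Gaussians. Its resolvent has two variational formulas, dual to each other. Explicit trial functions make them agree to second order.

\vskip.1in
\noindent{\it Sketch of the proof of Theorems \ref{general}, \ref{main} and \ref{scaling}.}
For $\phi=C-q$, Lemma \ref{key} gives
\[
\delta\wh\phi+\wh\phi^{\,2}\approx\theta\,\wh{\phi^2}.
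\]
Let $r(\lambda)=\lambda^{-a}\wh\phi(\lambda)$. Lemma \ref{comp} gives a maximum principle, which bounds $r$ from above. When $\delta=0$, expanding a square shows that $r$ is almost superharmonic for a random walk in $\log\lambda$. Together these facts force $r$ to converge to a positive limit. The estimates are stable when $\delta$ is small. For the SK model we must also check that $q=q_*$.

\vskip.1in
\noindent{\it Sketch of the proof of Theorem \ref{tap}.}
Up to errors of order $T^{-a}$, the time average of any function of $(s,y)$ is an affine function of $\overline y-\kappa\overline s$. This variable is the limit of $r_i$.

\section{Complete proofs}
We write $\lesssim$ for an inequality up to a constant independent of $N$, and later independent of $\lambda$.

\subsection{Some estimates}
Removing a spin changes $\xi$ slightly. We therefore allow the covariance to be $N\xi_N(R)$, where the $\xi_N$ are power series with nonnegative coefficients (constant and linear terms included) that converge to $\xi$ locally uniformly in the disc of radius $2$. Call such a sequence \emph{admissible}. By Gaussian interpolation it has the same limiting free energy as $\xi$.

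Let $\sigma^{(k)}$ be $\sigma$ with the $k$th spin flipped, and let $\partial_kf(\sigma)=\sigma_k(f(\sigma)-f(\sigma^{(k)}))/2$. Then $y_j=\partial_jH$, the flip rates are $c_j=(1-\sigma_j\tanh y_j)/2$, and
\[
Lf=\sum_j(\tanh y_j-\sigma_j)\partial_jf,\qquad -\avg{fLf}\le\avg{|\partial f|^2}.
\]
Let $P_t=e^{tL}$. For any $\tau$ independent of the trajectory given $H$, the last bound and stationarity give
\begin{equation}\label{conserve}
\ee\bigl(R(\sigma(t),\tau)-R(\sigma(0),\tau)\bigr)^2\le2t/N .
\end{equation}

Write $H(\sigma)=g\cdot\bx(\sigma)+h\sum\sigma_i$, with $g$ a finite dimensional standard Gaussian vector. For $r\le3$ and real numbers $a_I$ indexed by sets of $r$ sites,
\begin{equation}\label{walsh}
\Bigl|\sum_Ia_I\partial_I\bx(\sigma)\Bigr|^2\lesssim N^{1-r}\sum_Ia_I^2 .
\end{equation}
Indeed, the Fourier-Walsh coefficients of $g\cdot\bx$ are independent, with variances $w_A$ that depend only on $|A|$. By Cauchy-Schwarz and symmetry, the left side is at most $\binom Nr^{-1}\sum_Aw_A\binom{|A|}r^2\sum_Ia_I^2$. The $p$-spin term has degree at most $p$, so the sum over $A$ is $O(N)$.

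Let $J_{jk}=\partial_j\partial_kH$, and let $\cg$ be the set of $H$ with $\max_\sigma\|J(\sigma)\|_{\mathrm{op}}\le A_0$. By \eqref{walsh} and a union bound over $\sigma$ and a net of the sphere, $\pp(\cg^c)\le e^{-A_1N}$, where $A_1$ can be made as large as we like by the choice of $A_0$. In the same way, the seminorm $\|H\|_*=\max_\sigma|\partial H(\sigma)|$ has mean $O(\sqrt N)$. Also $\|g\cdot\bx\|_*\lesssim|g|$.

\begin{lmm}\label{grad}
Let $H\in\cg$, and let $P_t'$ be the semigroup of any other Hamiltonian $H'$. For bounded $t$ and any $f$ with $\max|\partial f|\le1$,
\[
|\partial P_tf|\lesssim1,\qquad P_t(f^2)-(P_tf)^2\lesssim1,\qquad |P_t'f-P_tf|\lesssim\|H-H'\|_* .
\]
\end{lmm}
\begin{proof}
We use the Bakry-\'Emery method \cite{bgl}. Put $b_{jk}=\partial_k\tanh y_j$. Then $b_{jk}=\sech^2(y_j)J_{jk}+O(J_{jk}^2)$. The error matrix has bounded row and column sums, so $\|b\|_{\mathrm{op}}\lesssim1$. Also $|b_{jk}|\lesssim\sech^2(y_j)|J_{jk}|\le4c_j|J_{jk}|$. The product rule gives
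\begin{equation}\label{comm}
\partial_kLf=L\partial_kf-\partial_kf+\sum_jb_{jk}\,\partial_jf(\sigma^{(k)}),
\end{equation}
and $\partial_jf(\sigma^{(k)})=\partial_jf-2\sigma_k\partial_j\partial_kf$. Therefore
\begin{align*}
L|\partial f|^2-2\partial f\cdot\partial Lf
&\ge\sum_{j,k}\bigl(4c_j(\partial_j\partial_kf)^2+4\sigma_kb_{jk}\,\partial_kf\,\partial_j\partial_kf\bigr)-2\|b\|_{\mathrm{op}}|\partial f|^2\\
&\ge-\sum_{j,k}\frac{b_{jk}^2}{c_j}(\partial_kf)^2-2\|b\|_{\mathrm{op}}|\partial f|^2\ \ge\ -O(1)|\partial f|^2 .
\end{align*}
Differentiating $P_u|\partial P_{t-u}f|^2$ in $u$ proves the first bound. The second follows because $P_t(f^2)-(P_tf)^2\le4\int_0^tP_u|\partial P_{t-u}f|^2du$. The third follows from $P_t'-P_t=\int_0^tP'_{t-u}(L'-L)P_u\,du$ and $|(L'-L)f|\le\|H-H'\|_*|\partial f|$.
\end{proof}

Call a uniformly bounded function $F(H,\sigma)$ \emph{regular} if it is invariant under relabeling the sites and, for $H\in\cg$ and all $H'$,
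\[
|F(H,\sigma)-F(H',\sigma)|\lesssim N^{-1/2}\|H-H'\|_*,\qquad|\partial F(H,\sigma)|\lesssim N^{-1/2}.
\]
By Lemma \ref{grad}, $\ee(R(\sigma(0),\sigma(t))\mid H,\sigma(0))$ is regular. So is $N^{-1}\sum u(y_i)$ for $u\in C^2_b$, by the argument that bounded $\|b\|_{\mathrm{op}}$. Let $\ee_\epsilon$ refer to the model with mixture $\xi_N(r)+\epsilon\sum_{p\ge2}4^{-p}r^p$.

\begin{lmm}\label{stab}
Let $F$ be regular and let $\sigma$ be drawn from $G$. Then $\var F(H,\sigma)\to0$, and $\lim_{\epsilon\to0}\limsup_N|\ee_\epsilon F-\ee F|=0$.
\end{lmm}
\begin{proof}
The perturbed Hamiltonian is $H+\sqrt\epsilon H'$ with $H'$ independent. Replacing it by $H$ in the first argument of $F$ costs $O(\sqrt\epsilon)+o(1)$. After this, we may modify $F$ off $\cg$, by infimal convolution and truncation, so that it is $O(N^{-1/2})$-Lipschitz in $g$ everywhere.

The conditional law $Q_\sigma$ of $g$ given $\sigma$ has density proportional to
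\[
\exp\bigl(-|g|^2/2+g\cdot\bx(\sigma)-\log Z(g)\bigr),
\]
where $Z$ is the partition function. It is $1$-strongly log-concave, a fact also exploited in \cite{al}. So it satisfies the Poincar\'e and transport-entropy inequalities with the Gaussian constants \cite{bgl}. In particular $\var(F\mid\sigma)\lesssim1/N$. By Jensen's inequality $\ee G(\sigma)\ge e^{-O(N)}$, so $Q_\sigma(\cg^c)\le e^{-N}$ if $A_0$ is large.

The function $F_0(\sigma)=\ee(F\mid\sigma)$ depends only on $\sum\sigma_i$. Obtain $\sigma'$ from $\sigma$ by flipping $d$ randomly chosen plus spins, one at a time. When $k$ plus spins remain, the next flip changes $F$ by $O((Nk)^{-1/2})$ on average, if $H\in\cg$. The total is $O(\sqrt{d/N})$. Next, $Q_{\sigma'}$ is the exponential tilt of $Q_\sigma$ by the vector $\bx(\sigma')-\bx(\sigma)$, whose length is $O(\sqrt d)$. Differentiating along the tilt and using the Poincar\'e inequality, we see that this changes the mean of $F(\cdot,\sigma')$ by $O(\sqrt{d/N})$. Thus
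\begin{equation}\label{holder}
|F_0(\sigma)-F_0(\sigma')|\lesssim\sqrt{d/N}.
\end{equation}

The limiting free energy is convex in $h$. It is also an infimum of functions with second derivative $\Phi_{xx}\le1$, so it is differentiable in $h$. By Gaussian concentration and Chernoff's bound, $N^{-1}\sum\sigma_i$ converges in probability to this derivative. With \eqref{holder}, this proves the first claim. By convexity the derivative is continuous as $\epsilon\to0$, so the second claim holds for $F_0$.

Finally, the relative entropy of the perturbed law of $(g,\sigma)$ with respect to the original one is at most $2\sqrt\epsilon\,\ee\max|H'|\lesssim\sqrt\epsilon N$. The chain rule and the transport-entropy inequality for $Q_\sigma$ give $|\ee_\epsilon(F-F_0)|\lesssim\epsilon^{1/4}$.
\end{proof}

Lemmas \ref{grad} and \ref{stab} show that for every admissible sequence,
\begin{equation}\label{conc}
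R(\sigma(0),\sigma(t))-C_N(t)\to0\quad\text{in probability.}
\end{equation}

\begin{lmm}\label{static}
For every admissible sequence, $y_N(\sigma(0))$ converges in law to $X_1$, and $\liminf_N C_N(t)\ge q_*$ for all $t$.
\end{lmm}
\begin{proof}
By uniqueness of the minimizer, the Parisi measure of the perturbed model tends weakly to $\mu$ as $\epsilon\to0$. Then $X_1$ converges in law, and the lower limit of the top of the support is at least $q_*$. So by Lemma \ref{stab} we may assume that all $\beta_p$ are nonzero.

For such models we use two standard facts. First, the overlaps $R_{\ell\ell'}$ of independent samples $\sigma^\ell$ from $G$ converge in law to the Ruelle cascade array with $R_{12}\sim\mu$ \cite[Chapters 2 and 3]{panchenko}. The proof uses only the convergence of the free energy and the differentiability of its limit in each $\beta_p$, so it applies to admissible sequences. Second, let $z_\ell$ be conditionally Gaussian with covariance $\xi'(R_{\ell\ell'})$, where $R_{\ell\ell}=1$, and let $W=\lim_nn^{-1}\sum_{\ell\le n}\cosh(h+z_\ell)$. Then
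\begin{equation}\label{rpc}
\ee\bigl(u(h+z_1)\cosh(h+z_1)/W\bigr)=\ee u(X_1).
\end{equation}
See \cite{aj1}. For finitely supported $\mu$ this is the tilting formula for cascades \cite[Chapter 14]{talagrand} combined with Girsanov's theorem, and both sides are weakly continuous in $\mu$.

Summing over $\sigma_N$ gives $\ee\avg{u(y_N)}=\ee(\avg{u(y_N)\cosh y_N}^\circ/\avg{\cosh y_N}^\circ)$. Here $\circ$ refers to the system without spin $N$, which is admissible and independent of $y_N$ (see Step 1 below). This expression tends to the left side of \eqref{rpc}.

For the second claim, let $0<\epsilon<q_*$ and let $\tau$ be the average of $\sigma^2,\dots,\sigma^{n+1}$. By Jensen's inequality, the event that $R_{1\ell}>q_*-\epsilon$ for all $2\le\ell\le n+1$ has probability bounded away from zero. With probability tending to one, $|\tau|^2/N\le q_*+\epsilon+1/n$. Let $\mathbf m$ be the mean configuration at time $t/2$, started from $\sigma^1$. By \eqref{conserve}, $(\mathbf m-\sigma^1)\cdot\tau/N\to0$. By reversibility and \eqref{conc}, $|\mathbf m|^2/N-C_N(t)\to0$. Cauchy-Schwarz now gives $\liminf C_N(t)\ge(q_*-\epsilon)^2/(q_*+\epsilon+1/n)$.
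\end{proof}

\subsection{Proof of Proposition \ref{dmft}}
\noindent{\it Step 1: the cavity.} Write $\sigma=(\rho,s)$ with $s=\sigma_N$, and $H=H^\circ(\rho)+sy(\rho)$, where $y=h+z$. The Gaussian processes $H^\circ$ and $z$ are independent, with covariances
\[
\frac N2\Bigl[\xi_N\Bigl(\frac{\rho\cdot\rho'+1}N\Bigr)\pm\xi_N\Bigl(\frac{\rho\cdot\rho'-1}N\Bigr)\Bigr].
\]
Thus the $H^\circ$ form an admissible sequence. We can write $z=g\cdot\bz(\rho)$, with $g$ independent of $H^\circ$ and $\bz(\rho)\cdot\bz(\rho')=\xi'(R(\rho,\rho'))+o(1)$ uniformly. By \eqref{walsh},
\begin{equation}\label{zb}
\Bigl|\sum_ja_j\partial_j\bz\Bigr|^2\lesssim\frac{|a|^2}N,\qquad\Bigl|\sum_ja_j\partial_j\partial_k\bz\Bigr|^2\lesssim\frac{|a|^2}{N^2}.
\end{equation}
Let $\rho_t$ be the stationary dynamics of $H^\circ$, and let $\rho^2,\rho^3,\dots$ be independent samples from $G^\circ$. Autocorrelation functions are $1$-Lipschitz. So from any subsequence we can extract one along which $C_N^\circ\to C^\circ$ and the overlap array of $\rho^1=\rho_0,\rho^2,\dots$ converges in law. Put $M=\xi'(C^\circ)$.

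\vskip.05in
\noindent{\it Step 2: covariances.} By \eqref{conc}, the completely monotone functions $\ee\avg{\bz\cdot P_t^\circ\bz}^\circ$ converge to $M$. Their spectral measures have third moment at most $\sum_k\ee\avg{|\partial_kL^\circ\bz|^2}^\circ$. By \eqref{comm} and \eqref{zb}, $|\partial_kL^\circ\bz|^2$ is $O(1/N)$ when $H^\circ\in\cg$, and $O(1)$ always. So the third moments are bounded. Hence $M\in C^2[0,\infty)$, and
\[
\ee\bigl\langle|L^\circ\bz-\epsilon^{-1}(P^\circ_\epsilon\bz-\bz)|^2\bigr\rangle^\circ\lesssim\epsilon .
\]
Run independent copies of the dynamics from $\rho_t$ and $\rho_u$, for times $\epsilon,\epsilon'\ge0$. By reversibility, the endpoints form a stationary pair at time distance $|t-u|+\epsilon+\epsilon'$. So \eqref{conc} gives $P^\circ_\epsilon\bz(\rho_t)\cdot P^\circ_{\epsilon'}\bz(\rho_u)\to M(|t-u|+\epsilon+\epsilon')$. Taking difference quotients, we get
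\begin{equation}\label{gram}
(L^\circ)^i\bz(\rho_t)\cdot(L^\circ)^j\bz(\rho_u)\to M^{(i+j)}(|t-u|),\qquad i,j\in\{0,1\},
\end{equation}
in probability. These products are bounded, by \eqref{zb}. In the same way \eqref{conserve} gives, for $\ell\ge2$,
\begin{equation}\label{gram2}
\bz(\rho_t)\cdot\bz(\rho^\ell)-\xi'(R_{1\ell})\to0,\qquad L^\circ\bz(\rho_t)\cdot\bz(\rho^\ell)\to0 .
\end{equation}

\vskip.05in
\noindent{\it Step 3: change of measure.} Let $D_jz=z(\rho^{(j)})-z(\rho)$. For $j<N$, whenever $|D_jz|\le N^{-2/5}$, replace the rate $c_j$ by $c_j^\circ e^{sD_jz/2}$. The new rates are reversible for $G$, and their ratio to the old ones tends to $1$ uniformly. By comparison of Dirichlet forms, the difference of the two resolvents $(1-L)^{-1}$ tends to zero in operator norm on $L^2(G)$. By polynomial approximation, so does the difference of the semigroups. We may therefore compute finite dimensional laws with the new rates.

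Fix $T$. As reference measure, let $\rho_t$ be as in Step 1, and let $s_0,s_1,\dots,s_n$ be independent fair signs, taken by $s(t)$ at time $0$ and at the Poisson times $t_k\le T$. Under this measure $\rho_t$ is independent of $g$ and visits $O(N)$ configurations. So with probability tending to one, $|D_jz|\le N^{-2/5}$ for all $j$ along the path. On this event the density of the modified dynamics is
\[
\Lambda_N=\frac{e^{s_0y(\rho_0)}}{\avg{\cosh y}^\circ}\ e^{E_N}\prod_{k=1}^n\bigl(1+s_k\tanh y(\rho_{t_k})\bigr),
\]
where
\begin{align*}
E_N&=\frac12\int_0^Ts(u)\,dz(\rho_u)-\int_0^T\sum_jc_j^\circ(e^{s(u)D_jz/2}-1)\,du\\
&=U_N-\frac18\int_0^T\sum_jc_j^\circ(D_jz)^2\,du+O(N^{-1/5}).
\end{align*}
Here $U_N=\frac12\int_0^Ts\,d\cm$, with $\cm_u=z(\rho_u)-z(\rho_0)-\int_0^uL^\circ z$.

The sum $\sum_jc_j^\circ(D_jz)^2$ is a quadratic form in $g$ with operator norm $O(1/N)$, by \eqref{zb}. Since $|\bz|$ is constant, its trace is $-2\bz\cdot L^\circ\bz$. By \eqref{gram}, the sum therefore converges in $L^2$ to $-2M'(0)$.

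\vskip.05in
\noindent{\it Step 4: the limit.} Given everything except $g$, the variables $z(\rho_t)$, $z(\rho^\ell)$ and $U_N$ are jointly Gaussian. By \eqref{gram}, the conditional covariance of $z(\rho_t)$ and $\cm_u$ tends to
\[
M(|t-u|)-M(t)-\int_0^uM'(|t-r|)\,dr=2\bigl(M(t-u\wedge t)-M(t)\bigr).
\]
For a fixed path $s$, \eqref{gram} also shows that the conditional variance of $U_N$ tends to a constant. Since $\cm$ is a martingale, this constant is $-M'(0)T/2$.

Call the limits $z(t)$, $z_\ell$ and $U$. Let $\bar z$ be the $L^2$ limit of the time averages of $z(t)$, and put $\eta=z-\bar z$, $x=h+\bar z$ and $K=M-M(\infty)$. Then $\eta$ has covariance $K$, and
\begin{equation}\label{shift}
\cov(\eta(t),s_0\eta(0)+U)=K(t)s_0-\int_0^tK'(t-u)s(u)\,du,\qquad t\le T .
\end{equation}
The covariance of $(\eta,U)$ does not involve the overlap array. By the formulas above and \eqref{gram2}, $(\eta,U)$ is uncorrelated with $\bar z$ and with $z_\ell$, $\ell\ge 2$. So it is independent of $x$ and of $W=\lim_n n^{-1}\sum_{\ell=2}^n\cosh(h+z_\ell)$.

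The average $\avg{\cosh y}^\circ\ge1$ is approximated in $L^2$ by empirical averages over the $\rho^\ell$, uniformly in $N$. Thus $\Lambda_N$ converges in law, jointly with the other variables, to
\[
\Lambda=\frac{e^{s_0x+K(0)/2}}{W}\cdot e^{s_0\eta(0)+U-(K(0)+\var U)/2}\cdot\prod_k\bigl(1+s_k\tanh(x+\eta(t_k))\bigr).
\]
The first factor has mean $\ee(\cosh(h+z(0))/W)$, which is $1$ by exchangeability. It gives $x$ some law, and gives $s_0$ the conditional mean $\tanh x$. For each path $s$, the second factor shifts $\eta$ by \eqref{shift}. The third is then the update rule of the $(x,K)$-process. In particular $\ee\Lambda=1$, so the $\Lambda_N$ are uniformly integrable. Hence $(\sigma_N,y_N)$ converges to the $(x,K)$-process along our subsequence.

To identify the law of $x$, let $\kappa=K(0)$. We have $y(0)=x+\kappa s_0+\eta(0)$, so
\[
\ee\frac{e^{i\tau y(0)}}{\cosh y(0)}=e^{-\kappa(1+\tau^2)/2}\,\ee\frac{e^{i\tau x}}{\cosh x},\qquad\tau\in\rr .
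\]
Thus the law of $y(0)$ determines that of $x$. By Lemma \ref{static}, $y(0)$ has the law of $X_1$, and $C^\circ(\infty)\ge q_*$. By \eqref{mixture}, $x$ has the law of $X_{C^\circ(\infty)}$. Let $\mathcal TC$ denote the function $\ee\chi_{x,K}$ in \eqref{fixed}. By the remark after the proposition, we have shown that $C_N\to\mathcal TC^\circ$ along the subsequence.

\vskip.05in
\noindent{\it Step 5: uniqueness.} Suppose $K(0)=\tilde K(0)$. Given $n$ update times, Gaussian interpolation and the second line of \eqref{eff} show that replacing $K$ by $\tilde K$ changes the probability of each sequence $s_0,\dots,s_n$ by $O(\sum_{1\le j<k\le n}|K-\tilde K|(t_k-t_j))$. Sum over the $2^{n+1}$ sequences and average over the Poisson process. For bounded $t$, this gives
\[
|\mathcal TC-\mathcal T\tilde C|(t)\lesssim\int_0^t|C-\tilde C|(u)\,du .
\]
Let $\mathcal C$ consist of all subsequential limits of $C_N$, for all admissible sequences, together with all solutions of \eqref{fixed} of the stated kind. By Step 4, $\mathcal C\subseteq\mathcal T\mathcal C$. So the diameter $\Delta(t)$ of $\{C(t):C\in\mathcal C\}$ satisfies $\Delta(t)\lesssim\int_0^t\Delta$, and vanishes. Together with \eqref{conc} and Step 4, this proves the proposition. \qed

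\subsection{Proof of Theorem \ref{general}}
\noindent{\it Step 1: the equation.} This step applies to every model. By \eqref{mixture}, $S(r)=\ee\Psi_{X_{q_*}}(\xi'(r)-\xi'(q_*))$ for $r\ge q_*$. This function is increasing, and $\wh{\xi'(C)}\ge\xi'(\wh C)$ by Jensen's inequality. So \eqref{fixed} and \eqref{key1} give
\begin{equation}\label{above}
\wh C(\lambda)-S(\wh C(\lambda))\ge\frac{\lambda}{1+\lambda}(1-S(1))^2>0 .
\end{equation}
Now use \eqref{fixed} with $C(\infty)$ in place of $q_*$. Then $K(\infty)=0$, and letting $\lambda\to0$ in \eqref{key2} gives $C(\infty)=S(C(\infty))$. Since $\wh C$ takes every value in $(C(\infty),1)$, \eqref{above} shows that there is no larger fixed point. So $C(\infty)=q$. This is an analog of the maximum theorem of mode-coupling theory \cite{gotze, gs}.

Assume $q>0$. Put $\phi=C-q$ and $\phi_n=\wh{\phi^n}$. We have $K=\xi''(q)\phi+\frac12\xi'''(q)\phi^2+O(\phi^3)$. By H\"older's inequality, $\phi_1^3$ and $\phi_1\phi_2$ are at most $\phi_3$. Expanding \eqref{key2} and averaging over $x=X_q$, we get
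\[
\phi_1=\ee(v^2)k_1+2\ee(m^2v^2)k_2-\ee(v^3)k_1^2+O(\phi_3+\lambda).
\]
In the notation \eqref{theta2}, this is
\begin{equation}\label{quad}
\delta\phi_1+\phi_1^2=\theta\phi_2+O(\phi_3+\lambda).
\end{equation}

\vskip.05in
\noindent{\it Step 2: the upper bound.} In this step assume only that $\delta\ge0$ and $0<\theta<1$. Let $\psi(t)=t^{-a}/\Gamma(1-a)$. By \eqref{adef}, $\wh\psi=\lambda^a$ and $\theta\wh{\psi^2}=\lambda^{2a}$. The spectral density of $\psi$ is proportional to $\omega^{a-1}$. Let $Y>1$ have density proportional to $y^{a-1}(y-1)^{a-1}$, so that $\pp(Y>y)\asymp y^{2a-1}$. Define
\[
r(\lambda)=\lambda^{-a}\phi_1(\lambda),\qquad r_2(\lambda)=\theta\lambda^{-2a}\phi_2(\lambda),\qquad\tilde r(\lambda)=\ee\, r(\lambda Y).
\]
Then \eqref{prod} and \eqref{quad} give
\begin{equation}\label{req}
\theta\,\wh{\phi\psi}=\lambda^{2a}\tilde r,\qquad r^2+\delta\lambda^{-a}r=r_2+O\bigl(\lambda^{-2a}(\phi_3+\lambda)\bigr).
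\end{equation}
Each $\phi_n$ increases with $\lambda$, and $\phi_n/\lambda$ decreases. In particular,
\begin{equation}\label{lip}
y^{-1}\le r(\lambda y)/r(\lambda)\le y\qquad(y\ge1).
\end{equation}

Fix $b>0$ and $\lambda_0\le1$, and let $r^*(\lambda)=\max\{b,\max_{[\lambda,\lambda_0]}r\}$. We claim that for $\lambda\le\lambda_0/2$, with a constant depending on $b$ and $\lambda_0$,
\begin{equation}\label{rec}
r^*(\lambda)-r^*(2\lambda)\lesssim\lambda^{1-2a}+\frac{\lambda^{-2a}\phi_3(\lambda)}{r^*(\lambda)} .
\end{equation}
If the left side is positive, then $r^*:=r^*(\lambda)$ equals $r(\lambda')$ for some $\lambda'\in[\lambda,2\lambda)$. Since $\phi\le1$, on $[\lambda',\infty)$ the function $\wh\phi$ is at most the transform of $r^*\psi+2e^{-\lambda_0t}$. Lemma \ref{comp} with $f=\phi$ gives $r_2(\lambda')\le r^*\tilde r(\lambda')+O(\lambda^{1-2a})$. Also, since $r\le\lambda_0^{-a}$ on $[\lambda_0,\infty)$,
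\[
\tilde r(\lambda')\le r^*-\pp(Y\ge2)\bigl(r^*-r^*(2\lambda)\bigr)+O(\lambda^{1-2a}).
\]
Inserting these two bounds into \eqref{req} at $\lambda'$ proves \eqref{rec}.

Take $b=\lambda_0=1$ and put $p(\lambda)=\lambda^ar^*(\lambda)$. Fix $\iota\in(0,1)$ with $(2+\iota)a<1$. For $t\le1/\lambda$ we have $\phi(t)\le2\phi_1(1/t)\le2r^*(\lambda)t^{-a}$. As $\phi$ decreases and $\phi^3\le\phi^{2+\iota}$, it follows that $\phi_3(\lambda)\lesssim p(\lambda)^{2+\iota}$. So \eqref{rec} and \eqref{lip} give
\[
r^*(\lambda)\le r^*(2\lambda)\bigl(1+O(p(2\lambda)^\iota)\bigr).
\]
Now $p(\lambda)\le\max\{\phi_1(\sqrt\lambda),\lambda^{a/2}\}$, which tends to $0$. Once $p$ is small, the last display makes it decrease geometrically as $\lambda$ is halved. So the product of the factors converges and $r^*$ is bounded. We conclude that
\begin{equation}\label{upper}
r\lesssim1,\qquad\phi(t)\lesssim t^{-a},\qquad\lambda^{-2a}(\phi_3+\lambda)\lesssim\lambda^{\iota a}\quad(\lambda\le1).
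\end{equation}

\vskip.05in
\noindent{\it Step 3: an almost monotone quantity.} The transform of $(\phi-r(\lambda)\psi)^2$ at $\lambda$ is nonnegative. This says that $r_2\ge2r\tilde r-r^2$. Put
\[
I(\lambda)=\ee\int_\lambda^{\lambda Y}r(u)\frac{du}u=\int_1^\infty r(\lambda y)\,\pp(Y>y)\frac{dy}y .
\]
Then
\begin{equation}\label{mono}
-\lambda I'(\lambda)=r-\tilde r\ge\frac{r^2-r_2}{2r}.
\end{equation}
By \eqref{lip} and the boundedness of $r$,
\begin{equation}\label{Ir}
r\lesssim I\lesssim r^{1-2a}.
\end{equation}

\vskip.05in
\noindent{\it Step 4: convergence.} Under the hypotheses of the theorem, $\delta=0$ and $0<\theta<1$. Since $S(q)=q$ and $S'(q)=1$, \eqref{above} gives $\phi_1^2\gtrsim\lambda$ for $\lambda\le1$. If $\phi$ were square integrable, Cauchy-Schwarz would give $\phi_1=o(\sqrt\lambda)$. So $\int\phi^2=\infty$, that is, $\lambda=o(\phi_2)$ as $\lambda\to0$. Since $\phi_3\le\lambda T+\phi(T)\phi_2$ for every $T$, also $\phi_3=o(\phi_2)$. Hence \eqref{quad} gives $r_2=(1+o(1))r^2$.

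By \eqref{mono} and \eqref{Ir}, $-\lambda(\log I)'\ge-o(1)$. So $I\ge\lambda^{o(1)}$, and then $r\ge\lambda^{o(1)}$. Now \eqref{req} and \eqref{upper} give the better estimate $r_2=(1+O(\lambda^{\iota a/2}))r^2$, and therefore $-\lambda(\log I)'\ge-O(\lambda^{\iota a/2})$. Since $I$ is bounded, it converges to a positive limit as $\lambda\to0$.

In the variable $\log\lambda$, the function $r$ is bounded and Lipschitz, and $I$ is its convolution with an integrable kernel. The Fourier transform of the kernel is $(\ee Y^{i\tau}-1)/(i\tau)$, which has no real zeros because $Y$ has a density. By the Wiener-Pitt theorem \cite[Section 4.8]{bgt}, $r(\lambda)$ tends to a limit $r_0>0$. Karamata's theorem and the monotone density theorem \cite[Section 1.7]{bgt} give $\phi(t)\sim r_0t^{-a}/\Gamma(1-a)$. \qed

\subsection{Proof of Theorem \ref{main}}
\begin{lmm}\label{sk}
In the SK model with $q_*>0$, the largest fixed point of $S$ is $q_*$. If $S'(q_*)=1$, then the right derivative $S''(q_*)$ is negative.
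\end{lmm}
\begin{proof}
Take $h\ge0$ and put $k=\beta^2q_*$. For $r\ge q_*$, It\^o's formula gives
\[
S'(r)=\beta^2\ee\sech^4X_r,\qquad S''(r)=\beta^4\ee(4\sech^4X_r-6\sech^6X_r).
\]

Suppose first that $h>k$. The drift of $X$ points away from $0$. So $|X_{q_*}|$ stochastically dominates $|h+\sqrt kw|$, and hence $|k+\sqrt kw|$. Thus $q_*\ge\Psi_0(k)$. Now $1-\Psi_0(k)$ is the least mean square error in estimating a fair sign $s$ from $ks+\sqrt kw$, and the best linear estimator has error $1/(1+k)$. So $q_*\ge k/(1+k)$, which means $\beta^2(1-q_*)\le1$. Therefore $S'(r)<\beta^2(1-S(r))\le1$ on $[q_*,1]$, and the lemma holds.

Now suppose that $h\le k$. Let $Z_u=h+\beta B_u$. By Girsanov's theorem and the equation for $\Phi$, the density of $X$ with respect to $Z$ on $[0,r]$ is
\[
\exp\Bigl(\int_0^r\mu([0,u])\,d\Phi(u,Z_u)\Bigr)=\exp\Bigl(\Phi(r,Z_r)-\int\Phi(u,Z_u)\,\mu(du)\Bigr).
\]
So the density $p(y)$ of $|X_r|$ is proportional to
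\[
\cosh(y)\cosh\Bigl(\frac{hy}{\beta^2r}\Bigr)e^{-y^2/2\beta^2r}\ \ee\Bigl(e^{-\int\Phi(u,|Z_u|)\mu(du)}\Bigm||Z_r|=y\Bigr).
\]
Each $\Phi(u,\cdot)$ is even and convex, and bridges of reflected Brownian motion increase stochastically with their endpoint. So the last factor is nonincreasing in $y$. As $h\le\beta^2r$, it follows that $p/\cosh^2$ is strictly decreasing. The function $4\sech^2-6\sech^4$ has integral zero over $(0,\infty)$, and changes sign once, from negative to positive. Hence $S''<0$ on $[q_*,1]$. With \eqref{opt}, this proves the lemma.
\end{proof}

By Lemma \ref{sk}, $q=q_*$, and \eqref{theta2} reduces to \eqref{theta}. On the AT line $S'(q_*)=1$ by definition. In the spin glass phase, the support of $\mu$ contains an interval ending at $q_*$ \cite{l2,l3}. On that interval $S(r)=r$, so again $S'(q_*)=1$. Thus Theorem \ref{general} applies in both cases.

Finally, almost everywhere on that interval,
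\[
0=S''(r)=\beta^4\,\ee\bigl(\Phi_{xxx}^2-2\mu([0,r])\Phi_{xx}^3\bigr),
\]
by a known identity \cite{ac2,l2}. At $q_*$ we have $\Phi_{xx}=v$ and $\Phi_{xxx}=-2mv$. Letting $r\uparrow q_*$ gives $\mu([0,q_*))=\theta$. \qed

\subsection{Proof of Theorem \ref{scaling}}
The Parisi measure is continuous in $(\beta,h)$, so $q_n\to q_*$, $\theta_n\to\theta$ and $\delta_n\to0$. Every limit point of $C_n$ solves \eqref{fixed}, so $C_n\to C$. By Lemma \ref{sk}, $q_n$ is the largest fixed point at $(\beta_n,h_n)$. Thus Steps 1--3 in the proof of Theorem \ref{general} apply at these points. Their constants are uniform in large $n$, because the smallness of $p$ is needed only at one fixed $\lambda$. Write $r^{(n)}$ and $I^{(n)}$ for the corresponding functions, and keep $r$, $I$ and $r_0$ for the limit point.

Let $f_n(t)=\delta_n^{-1}(C_n(\delta_n^{-1/a_n}t)-q_n)$. By \eqref{upper}, $f_n\lesssim t^{-a_n}$. Pass to a subsequence along which $f_n$ converges to a completely monotone function $f$. Equation \eqref{quad} becomes
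\begin{equation}\label{fn}
\wh f_n+\wh f_n^{\,2}=\theta_n\wh{f_n^2}+O\bigl(\delta_n\wh{f_n^3}+\delta_n^{1/a_n-2}\lambda\bigr).
\end{equation}
Since $\delta_nf_n\le1$ and $2a<1$, dominated convergence gives $\wh f+\wh f^{\,2}=\theta\wh{f^2}$. This is the transform of the equation in \eqref{scaleq}.

Next we show that $r_f(\lambda):=\lambda^{-a}\wh f(\lambda)=\lim_n r^{(n)}(\delta_n^{1/a_n}\lambda)$ tends to $r_0$ as $\lambda\to\infty$. Take $b>r_0$, and choose $\lambda_0$ so that $r<b$ on $(0,\lambda_0]$. For any fixed $\lambda_1<\lambda_0$, we have $r^{(n)}\le b$ on $[\lambda_1,\lambda_0]$ when $n$ is large. Summing \eqref{rec} over dyadic scales below $\lambda_1$ and using \eqref{upper}, we get $r_f\le b+O(\lambda_1^{\iota a})$. Hence $r_f\le r_0$.

In the other direction, let $I_0=I(0+)=r_0\,\ee\log Y$. As long as $I^{(n)}\ge I_0/2$, \eqref{Ir} bounds $r^{(n)}$ from below. Then \eqref{req}, \eqref{upper} and \eqref{mono} give
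\[
-\lambda\frac{d}{d\lambda}I^{(n)}\ge-\tfrac12\delta_n\lambda^{-a_n}-O(\lambda^{\iota a_n}).
\]
Integrate from a small $\lambda_1$, where $I^{(n)}$ is close to $I_0$, down to $\delta_n^{1/a_n}\Lambda$ with $\Lambda$ large. The total loss is small, so $I^{(n)}$ does stay above $I_0/2$. Letting $n\to\infty$ and then $\lambda_1\to0$, we obtain
\[
\int_1^\infty\bigl(r_0-r_f(\Lambda y)\bigr)\pp(Y>y)\frac{dy}y\lesssim\Lambda^{-a}.
\]
The integrand is nonnegative, so \eqref{lip} forces $r_f(\Lambda)\to r_0$. By Karamata's theorem and monotonicity, $f(t)\sim ct^{-a}$ as $t\to0$.

For uniqueness, let $\tilde f$ be another solution of \eqref{scaleq}, and let $f_b(t)=\tilde f(bt)$ with $b>1$. Then $f_b$ solves the same equation, and $\wh f_b<\wh f$ for large $\lambda$. Suppose that $\wh f_b(\lambda)=\wh f(\lambda)$ somewhere, and take the largest such $\lambda$. By \eqref{prod},
\[
\wh{f_b^2}(\lambda)\le\wh{f_bf}(\lambda)<\wh{f^2}(\lambda),
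\]
where the second inequality is strict because $f$ is not constant. But the equation makes the two ends equal. So $\wh f_b<\wh f$ everywhere. Letting $b\downarrow1$ and exchanging the roles gives $\tilde f=f$. In particular, the whole sequence $f_n$ converges.

It remains to treat the integrals. By \eqref{fn}, $\wh f_n\lesssim\wh{f_n^2}+\lambda$. Since $f_n\lesssim t^{-a_n}$, the contribution of large $t$ to $\wh{f_n^2}$ can be absorbed in the left side. So $\wh f_n\lesssim\lambda$, that is, $\int f_n\lesssim1$. It follows that $f$ is integrable, $\int f_n^2\to\int f^2$ and $\delta_n\int f_n^3\to0$. Divide \eqref{fn} and its limiting form by $\lambda$, and let $\lambda\to0$. This gives $\int f_n=\theta_n\int f_n^2+o(1)\to\theta\int f^2=\int f$. \qed

\subsection{Proof of Lemma \ref{key}}\label{keysec}
By continuity we may take $K(t)=\sum_{k=1}^ne_k^2e^{-\omega_kt}$. Let $\mathbf e=(e_k)$, $\Omega=\mathrm{diag}(\omega_k)$ and $\kappa=K(0)$. Consider the Markov process $(s,\zeta)$ in which
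\[
d\zeta=-\Omega(\zeta-s\mathbf e)\,dt+\sqrt{2\Omega}\,dB,
\]
and $s$ is resampled at rate one with mean $\tanh y$, where $y=x+\mathbf e\cdot\zeta$. It is reversible for the law $\pi_x$ under which $s$ has mean $m$ and $w=\zeta-s\mathbf e$ is an independent standard Gaussian vector. Solving the linear equation for $\zeta$ shows that, started from $\pi_x$, the pair $(s,y)$ is the $(x,K)$-process.

The generator is $L_0+\Pi-1$, where $L_0$ is the Ornstein-Uhlenbeck operator at fixed $s$, and $\Pi$ is conditional expectation given $\zeta$. Let $(\cdot,\cdot)$ be the inner product of $L^2(\pi_x)$. Put $A=1-L_0/\lambda$ and $\|f\|_A^2=(f,Af)$. Then $\wh\chi=(s,(A+(1-\Pi)/\lambda)^{-1}s)$. Since $As=s$,
\begin{equation}\label{primal}
1-\wh\chi=\inf_f\bigl\{\|s-f\|_A^2+\lambda^{-1}\|f-\Pi f\|^2\bigr\}.
\end{equation}
If $\Pi\Xi=0$, then $(s,\Xi)=(s-f,\Xi)+(f-\Pi f,\Xi)$. So by Cauchy-Schwarz,
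\begin{equation}\label{dual}
1-\wh\chi\ge\frac{(s,\Xi)^2}{(\Xi,A^{-1}\Xi)+\lambda\|\Xi\|^2}.
\end{equation}
Put $\mathbf d=\lambda(\lambda+\Omega)^{-1}\mathbf e$. Note that $\mathbf d\cdot\mathbf e=\mathbf d\cdot(1+\Omega/\lambda)\mathbf d=k_1$.

\vskip.05in
\noindent{\it Proof of \eqref{key1}.} Let $\epsilon=k_1-|\mathbf d|^2=\mathbf d\cdot\Omega\mathbf d/\lambda$. Let $F(u)=\ee\tanh(x+u+\sqrt\epsilon\,w')$, with $w'$ standard Gaussian, and take $f=F(\mathbf d\cdot\zeta)$. Given $s$, the variable $\mathbf d\cdot\zeta+\sqrt\epsilon w'$ is Gaussian with mean $k_1s$ and variance $k_1$. So $(s,f)=\Psi$, where $\Psi=\Psi_x(k_1)$. Bessel's inequality for the first two Hermite polynomials gives
\[
F(u)^2+\epsilon F'(u)^2\le\ee\tanh^2(x+u+\sqrt\epsilon\,w').
\]
Hence $\|f\|_A^2\le\Psi$. Using $f+\alpha s$ in \eqref{primal}, we get
\[
1-\wh\chi\le1-\Psi-2\alpha(1-\Psi)+\alpha^2(1+1/\lambda).
\]
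Minimizing over $\alpha$ proves \eqref{key1}.

\vskip.05in
\noindent{\it The upper bound in \eqref{key2}.} Let $Q_{kl}=\lambda e_ke_l/(\lambda+\omega_k+\omega_l)$, so that $\mathbf e\cdot Q\mathbf e=k_2$. Put $D=1+vk_1+2m^2vk_2$, $\alpha=v/D$ and $\zeta'=\zeta-m\mathbf e$, and take
\[
f=m+\alpha\,\mathbf d\cdot\zeta'-\alpha m\,(\zeta'\cdot Q\zeta'-\tr Q-vk_2).
\]
Then $\Pi f=f$. We have $\zeta'=(s-m)\mathbf e+w$ and $(s-m)^2-v=-2m(s-m)$. Therefore
\[
f-s=-\frac{s-m}{D}+\alpha\bigl(\mathbf d-2m(s-m)Q\mathbf e\bigr)\cdot w-\alpha m\,(w\cdot Qw-\tr Q).
\]
Given $s$, the three terms lie in different Wiener chaoses. So
\[
\|f-s\|_A^2=\frac v{D^2}+\alpha^2k_1+2\alpha^2m^2k_2+4\alpha^2m^2v\ Q\mathbf e\cdot(1+\Omega/\lambda)Q\mathbf e .
\]
The first three terms add up to $v/D$. In the last one,
\[
Q\mathbf e\cdot(1+\Omega/\lambda)Q\mathbf e=\sum_{j,k,l}\frac{e_j^2e_k^2e_l^2\,\lambda(\lambda+\omega_k)}{(\lambda+\omega_k+\omega_j)(\lambda+\omega_k+\omega_l)}
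\le\sum_{j,k,l}\frac{e_j^2e_k^2e_l^2\,\lambda}{\lambda+\omega_j+\omega_k+\omega_l}=k_3 .
\]
Thus $1-\wh\chi\le v/D+4k_3$.

\vskip.05in
\noindent{\it The lower bound in \eqref{key2}.} Let $b=\mathbf e\cdot w=y-x-\kappa s$, and let $b_n$ be its $n$th Wick power. Then $\|b_n\|^2=n!\kappa^n$ and $(b_n,A^{-1}b_n)=n!k_n$. For $\vartheta\in\rr$, put
\begin{equation}\label{xi}
\Xi_\vartheta=(s-m)\,e^{(\vartheta-s)b-(\vartheta-s)^2\kappa/2}=(s-m)\sum_{n\ge0}\frac{(\vartheta-s)^n}{n!}\,b_n .
\end{equation}
The exponential is the density of the Gaussian centered at $\vartheta\mathbf e$ with respect to the one centered at $s\mathbf e$. Since $s-m$ has mean zero, $\Xi_\vartheta$ is orthogonal to every function of $\zeta$. In \eqref{dual}, take
\[
\Xi=\Bigl(1-\frac v2\,\partial_\vartheta^2\Bigr)\Xi_\vartheta\Big|_{\vartheta=-m}=(s-m)\sum_{n\ge0}\frac{\alpha_n(s)}{n!}\,b_n .
\]
With $\tau=-(s+m)$, we have $\alpha_0=1$, $\alpha_1=\tau$, $\alpha_2=\tau^2-v=-2m\tau$, and $|\alpha_n|\lesssim4^n$. Under the probability measure $v^{-1}(s-m)^2\pi_x$, the variable $\tau$ has mean $0$ and variance $v$. Using $k_n\le\kappa^{n-3}k_3$ for $n\ge3$, we obtain
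\[
(s,\Xi)=v,\qquad(\Xi,A^{-1}\Xi)=v\bigl(D+O(k_3)\bigr),\qquad\|\Xi\|^2\lesssim v .
\]
So $1-\wh\chi\ge v/(D+O(k_3+\lambda))$, as required. \qed

\subsection{Proof of Theorem \ref{tap}}
We keep the notation of the last subsection. Let $U(s,y)$ be continuous with $|U|\le1$, and put $\pi(x)=\int U\,d\pi_x$. This is the mean of $U(s,x+\kappa s+b)$, so its first two derivatives are bounded in terms of $\kappa$. Let
\[
V=U-\pi(x)-\pi'(x)\,b .
\]
We use the reduction principle for long range dependence \cite{taqqu}. Say that a function of $(s,b)$ has rank two if, given $s$, it is orthogonal to $1$ and $b$. Let $U_\pm$ be the conditional mean of $U$ given $s=\pm1$. Then $\pi'(x)=v(U_+-U_-)/2+(U,b)/\kappa$. So, modulo functions of rank two, $V$ is a linear combination of $s-m-vb$ and $(s-m)b$, with bounded coefficients. By \eqref{xi} and the identity $s(s-m)=v-m(s-m)$, we have in the same sense
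\[
\Xi_0\equiv s-m-vb+m(s-m)b,\qquad\partial_\vartheta\Xi_\vartheta|_{\vartheta=0}\equiv(s-m)b .
\]
Hence $V=V_1+V_2$, where $\Pi V_1=0$, $V_2$ has rank two, and both have norm $O(1)$ uniformly in $x$.

The quadratic form of $(A+(1-\Pi)/\lambda)^{-1}$ is at most $\lambda\|V_1\|^2$ at $V_1$. At $V_2$ it is at most $(V_2,A^{-1}V_2)\le k_2\|V_2\|^2/\kappa^2$. By the spectral theorem, the mean square of a time average over $[0,T]$ is at most three times this form at $\lambda=1/T$. Therefore
\[
\ee\bigl(\overline U-\pi(x)-\pi'(x)\overline b\bigr)^2\lesssim\wh{K^2}(1/T)+1/T .
\]
By continuity this holds for every completely monotone $K$ with $K(0)=\kappa$.

Now take $K=\beta^2(C-q_*)$. By Theorem \ref{main}, the right side is $O(T^{-2a})$. The second line of \eqref{eff} gives
\[
\overline b=\overline\eta-\frac1T\int_0^TK(u)\bigl(s(T-u)-s_0\bigr)du=\overline\eta+O(T^{-a}),
\]
and $\overline\eta$ is Gaussian with variance $O(T^{-a})$. So $\ee\,\overline b^{\,4}\lesssim T^{-2a}$. Since $x+\overline b=\overline y-\kappa\overline s$, Taylor's theorem gives
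\[
\ee\bigl(\overline U-\pi(\overline y-\kappa\overline s)\bigr)^2\lesssim T^{-2a},
\]
uniformly in $x$.

It remains to pass to finite $N$. The fields $y_i$ have bounded moments, since $\ee\avg{|y_N|^p}\le\ee\avg{|y_N|^p\cosh y_N}^\circ$. After truncating $y_i$, the joint moments of time averages are integrals of finite dimensional expectations. So Proposition \ref{dmft} shows that $(\overline{\sigma_i},\overline{y_i},\overline{U(\sigma_i,y_i)})$ converges in law to $(\overline s,\overline y,\overline U)$. As $r_i=\overline{y_i}-\kappa\overline{\sigma_i}$, the choices $U=u(y)/\|u\|_\infty$ and $U=s$ give the two assertions. \qed

\begin{thebibliography}{99}
\bibitem{al} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model. arXiv:2609.09103.
\bibitem{ac1} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. {\it Comm. Math. Phys.} {\bf 335} (2015).
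\bibitem{ac2} A. Auffinger and W.-K. Chen. On properties of Parisi measures. {\it Probab. Theory Related Fields} {\bf 161} (2015).
\bibitem{aj1} A. Auffinger and A. Jagannath. On spin distributions for generic $p$-spin models. {\it J. Stat. Phys.} {\bf 174} (2019).
\bibitem{aj2} A. Auffinger and A. Jagannath. Thouless-Anderson-Palmer equations for generic $p$-spin glasses. {\it Ann. Probab.} {\bf 47} (2019).
\bibitem{bgl} D. Bakry, I. Gentil and M. Ledoux. {\it Analysis and Geometry of Markov Diffusion Operators.} Springer, 2014.
\bibitem{bg} G. Ben Arous and A. Guionnet. Symmetric Langevin spin glass dynamics. {\it Ann. Probab.} {\bf 25} (1997).
\bibitem{bgt} N. H. Bingham, C. M. Goldie and J. L. Teugels. {\it Regular Variation.} Cambridge University Press, 1987.
\bibitem{cflprr} F. Caltagirone, U. Ferrari, L. Leuzzi, G. Parisi, F. Ricci-Tersenghi and T. Rizzo. On the critical slowing down exponents of mode coupling theory. arXiv:1111.6420.
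\bibitem{chatterjee} S. Chatterjee. Spin glasses and Stein's method. {\it Probab. Theory Related Fields} {\bf 148} (2010).
\bibitem{chen} W.-K. Chen. Variational representations for the Parisi functional and the two-dimensional Guerra-Talagrand bound. {\it Ann. Probab.} {\bf 45} (2017).
\bibitem{ds} A. Dembo and E. Subag. Dynamics for spherical spin glasses: Gibbs distributed initial conditions. arXiv:2503.23342.
\bibitem{ea} S. F. Edwards and P. W. Anderson. Theory of spin glasses. {\it J. Phys. F} {\bf 5} (1975).
\bibitem{flpr} U. Ferrari, L. Leuzzi, G. Parisi and T. Rizzo. On the two-steps relaxation of mean-field glasses: $p$-spin model. arXiv:1202.4168.
\bibitem{gotze} W. G\"otze. {\it Complex Dynamics of Glass-Forming Liquids: A Mode-Coupling Theory.} Oxford University Press, 2009.
\bibitem{gs} W. G\"otze and L. Sj\"ogren. General properties of certain non-linear integro-differential equations. {\it J. Math. Anal. Appl.} {\bf 195} (1995).
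\bibitem{grunwald} M. Grunwald. Sanov results for Glauber spin-glass dynamics. {\it Probab. Theory Related Fields} {\bf 106} (1996).
\bibitem{jt} A. Jagannath and I. Tobasco. Some properties of the phase diagram for mixed $p$-spin glasses. {\it Probab. Theory Related Fields} {\bf 167} (2017).
\bibitem{kt} T. R. Kirkpatrick and D. Thirumalai. $p$-spin-interaction spin-glass models: connections with the structural glass problem. {\it Phys. Rev. B} {\bf 36} (1987).
\bibitem{l1} P. Lopatto. Replica symmetry up to the de Almeida-Thouless line in the Sherrington-Kirkpatrick model. arXiv:2604.11921.
\bibitem{l2} P. Lopatto. Full replica symmetry breaking in the Sherrington-Kirkpatrick model. arXiv:2607.11756.
\bibitem{l3} P. Lopatto. Parisi measure of the Sherrington-Kirkpatrick model with external field. arXiv:2610.00127.
\bibitem{oa1} OpenAI. A spectral gap throughout the high-temperature Sherrington-Kirkpatrick phase. Preprint, github.com/openai/math, 2026.
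\bibitem{oa2} OpenAI. Critical mixing in the Sherrington-Kirkpatrick model. Preprint, github.com/openai/math, 2026.
\bibitem{panchenko} D. Panchenko. {\it The Sherrington-Kirkpatrick Model.} Springer, 2013.
\bibitem{pr} G. Parisi and T. Rizzo. Critical dynamics in glassy systems. arXiv:1205.3360.
\bibitem{sommers} H.-J. Sommers. Path-integral approach to Ising spin-glass dynamics. {\it Phys. Rev. Lett.} {\bf 58} (1987).
\bibitem{sz} H. Sompolinsky and A. Zippelius. Dynamic theory of the spin-glass phase. {\it Phys. Rev. Lett.} {\bf 47} (1981); Relaxational dynamics of the Edwards-Anderson model and the mean-field theory of spin-glasses. {\it Phys. Rev. B} {\bf 25} (1982).
\bibitem{szamel} G. Szamel. Glauber dynamics of the Sherrington-Kirkpatrick spin-glass model: a dynamical cavity method. arXiv:2611.04078.
\bibitem{talagrand} M. Talagrand. {\it Mean Field Models for Spin Glasses, Volume II.} Springer, 2011.
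\bibitem{taqqu} M. S. Taqqu. Weak convergence to fractional Brownian motion and to the Rosenblatt process. {\it Z. Wahrsch. Verw. Gebiete} {\bf 31} (1975).
\bibitem{toninelli} F. L. Toninelli. About the Almeida-Thouless transition line in the Sherrington-Kirkpatrick mean-field spin glass model. {\it Europhys. Lett.} {\bf 60} (2002).
\end{thebibliography}

\end{document}
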